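# Global monodromy transform for the string gravity and supergravity equations: Kasner exponents and cosmic censorship in four and higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alekseev's monodromy transform parametrizes the local analytic solutions of heterotic string gravity with $D-2$ commuting isometries. For interacting waves and cosmological fields we make this transform global and follow it to the singularity. Smooth solutions correspond one-to-one to pairs of smooth curves $\mathbf k_\pm(w)$ in a Grassmannian which obey an explicit inequality, and the integral equation is uniquely solvable on the whole domain. Every solution has Kasner exponents $p_j$ at every point $b$ of the singular boundary. Up to signs and multiples of $\pi$, the numbers $\pi p_j$ are the principal angles between the planes $\mathbf k_+(b)$ and $\mathbf k_-(b)$, and the curvature diverges wherever these planes differ. This yields strong cosmic censorship for unpolarized toroidal Gowdy space-times in heterotic string gravity and vacuum gravity for all $D\ge4$, in $5D$ minimal supergravity and in $4D$ Einstein–Maxwell theory. We also find the algebraic equations which select the general monodromy data of $5D$ minimal supergravity and of vacuum gravity.

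## Introduction

Interacting plane waves and inhomogeneous cosmologies are among the few settings in which strong gravitational fields can be followed up to a singularity. With $D-2$ commuting isometries the bosonic equations of heterotic string gravity are integrable [2], and Alekseev [1] constructed a monodromy transform for them. It labels a local analytic solution by two matrix functions $\mathbf k_\pm(w)$ and recovers the solution from a linear singular integral equation. Three questions remain open there. Solvability is established only near the point of normalization (see also [3]). The boundary $\alpha=0$, where the orbits degenerate, is described only for matched data $\mathbf k_+=\mathbf k_-$. Outside this class, the data of $5D$ minimal supergravity are not identified.

Some global results on the inverse problem are known in four dimensions. Hauser and Ernst [4] solved it for vacuum fields by a reduction to a Fredholm equation. Riemann–Hilbert treatments, which also allow singular derivatives at the wavefronts, are given in [5] for vacuum and in [6] for Einstein–Maxwell fields. In [6], solvability is proved for small data.

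The singularity has mostly been studied without integrability. For polarized vacuum fields the equation is linear, and the Kasner exponents are integrals of the data [7, 8]. For unpolarized $4D$ vacuum fields, Ringström proved that the asymptotic velocity exists at each point [10] and then established strong cosmic censorship for $T^3$ Gowdy space-times [11]; see also [9]. This was transferred to polarized Einstein–Maxwell fields in [12], and the $S^3$ vacuum case was treated recently in [13]. Conserved quantities which are regular at the singularity were built from the $4D$ vacuum Lax pair at non-real spectral parameter in [14]. We know of no earlier formula for the exponents of general unpolarized fields, even in $4D$ vacuum. Nor do we know of a censorship theorem for unpolarized Gowdy fields in the other theories listed below.

For spacelike isometries we prove the following.

* **(I)** The transform is a global bijection between smooth solutions and smooth admissible data. No smallness, analyticity or genericity is assumed.
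* **(II)** The Kasner exponents exist at every point of $\alpha=0$ and obey an explicit formula in the monodromy data. Unmatched data force the curvature to diverge.
* **(III)** Strong cosmic censorship holds for $T^{D-1}$ Gowdy space-times in heterotic string gravity and vacuum gravity with any $D\ge4$, in $5D$ minimal supergravity and in $4D$ Einstein–Maxwell theory.
* **(IV)** Explicit algebraic equations characterize the general data of $5D$ minimal supergravity and of vacuum gravity.

## Dynamical equations

We use the fields of [1], with $d=D-2\ge2$ isometries and $n\ge0$ Abelian vector fields. In the Einstein frame the Lagrangian is $R-d(\nabla\Phi)^2-\frac1{12}e^{-4\Phi}H_{MNP}^2-\frac12e^{-2\Phi}F_{MN}^2$, and
$$
ds^2=f(-\mathrm d\alpha^2+\mathrm d\beta^2)+e^{-2\Phi}\mathcal G_{ab}\,\mathrm dx^a\mathrm dx^b,\qquad \mathcal G>0,\qquad \det\mathcal G=\text{const}\cdot\alpha^2e^{2d\Phi}.
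$$
The two-form and vector potentials are an antisymmetric $d\times d$ matrix $\mathcal B$ and a $d\times n$ matrix $\mathcal A$. All fields depend only on $\xi=\beta+\alpha$ and $\eta=\beta-\alpha$. Coordinate subscripts denote derivatives of functions and components of one-forms.

Put $\mathcal E=\mathcal G+\mathcal B+\mathcal A\mathcal A^T$ and $j=\mathrm d\mathcal E-2\,\mathrm d\mathcal A\,\mathcal A^T$. The dynamical equations are
$$
(\alpha\mathcal Z_\eta)_\xi+(\alpha\mathcal Z_\xi)_\eta=\alpha\,(j_\xi\mathcal G^{-1}\mathcal Z_\eta+j_\eta\mathcal G^{-1}\mathcal Z_\xi),\qquad \mathcal Z=\mathcal E,\ \mathcal A. \tag{1}
$$
Write $\mathcal G=\mathsf e^T\mathsf e$ with $\det\mathsf e>0$, and define one-forms by
$$
\mathrm d\mathsf e\,\mathsf e^{-1}=S+Q,\qquad j=2\,\mathsf e^T(S+H)\,\mathsf e,\qquad C=\mathsf e^{-T}\mathrm d\mathcal A,\qquad P=(S+H,\ C).
$$
Here $S$ is symmetric, $Q$ and $H$ are antisymmetric, and $P$ is a $d\times(d+n)$ matrix. With $|\cdot|$ the Frobenius norm, the $\xi\xi$ and $\eta\eta$ Einstein equations read
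$$
\begin{gathered}
\partial_\xi\ln(\alpha f)=2\alpha\,\mathfrak e_\xi,\qquad \partial_\eta\ln(\alpha f)=-2\alpha\,\mathfrak e_\eta,\\
\mathfrak e_\mu=|S_\mu-\Phi_\mu I|^2+d\,\Phi_\mu^2+|H_\mu|^2+|C_\mu|^2 .
\end{gathered}\tag{2}
$$

## The spectral problem in an orthonormal frame

We use one result of [2], in the form stated in [1]. Equations (1) are equivalent to the following problem for square matrices of size $N=2d+n$, which are real in the sense $\overline{\mathbf\Psi(\bar w)}=\mathbf\Psi(w)$:
$$
\begin{gathered}
2(w-\xi)\mathbf\Psi_\xi=\mathbf U\mathbf\Psi,\qquad 2(w-\eta)\mathbf\Psi_\eta=\mathbf V\mathbf\Psi,\qquad \mathbf\Psi^T\mathbf W\mathbf\Psi=\mathbf W_o(w)=\mathbf W_o^T(w),\\
\partial_w\mathbf W=\mathbf\Omega=\begin{pmatrix}0&I_d&0\\ I_d&0&0\\0&0&0\end{pmatrix},\qquad \mathbf W_{(3)(3)}=I_n .
\end{gathered}\tag{3}
$$
Here $\mathbf U$ and $\mathbf V$ are projectors of rank $d$, independent of $w$. The fields are read off from $\mathbf W$. With $\Sigma^2=(w-\xi)(w-\eta)$, its expression in [1] factors as
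$$
\mathbf W=\mathbf E^T\operatorname{diag}(-\Sigma^2I_d,I_{d+n})\,\mathbf E,\qquad
\mathbf E=\begin{pmatrix}\mathsf e^{-T}&0&0\\(w-\beta)\mathsf e^{-T}-\mathsf e\widetilde{\mathcal B}&\mathsf e&0\\ \widetilde{\mathcal A}^T&\mathcal A^T&I_n\end{pmatrix}. \tag{4}
$$
The dual potentials obey $\mathrm d\widetilde{\mathcal B}=-2\alpha\,\mathsf e^{-1}{*H}\,\mathsf e^{-T}$ and $\mathrm d\widetilde{\mathcal A}=\widetilde{\mathcal B}\,\mathrm d\mathcal A-\alpha\,\mathsf e^{-1}{*C}$, where $*\mathrm d\xi=\mathrm d\xi$ and $*\mathrm d\eta=-\mathrm d\eta$. Hence
$$
\mathrm d\mathbf E\,\mathbf E^{-1}=\begin{pmatrix}Q-S&0&0\\2\alpha{*H}-2(w-\beta)S-\mathrm d\beta&Q+S&0\\-(\alpha{*C}+(w-\beta)C)^T&C^T&0\end{pmatrix}.
$$

From (3) we have $2(w-\xi)\mathbf W_\xi+\mathbf U^T\mathbf W+\mathbf W\mathbf U=0$. At $w=\xi$ this and $\mathbf U^2=\mathbf U$ give $\mathbf W\mathbf U=0$. So $\mathbf E\mathbf U\mathbf E^{-1}|_{w=\xi}$ has a single non-zero block row, the first one, of the form $(I_d,-2P')$. Substitution in the same identity gives $P'=P_\xi$.

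For a solution $\psi$ of the linear system write $\mathbf E\psi=(\rho,\chi)\in\mathbb C^d\oplus\mathbb C^{d+n}$. The system becomes
$$
D_\xi\rho=\frac{\rho-2P_\xi\chi}{2(w-\xi)},\qquad D_\xi\chi=-(w-\eta)P_\xi^T\rho, \tag{5}
$$
together with the equations obtained by $\xi\leftrightarrow\eta$. Here $D=\mathrm d-\mathbb K$ is the orthogonal connection with
$$
\mathbb K=\operatorname{diag}(K,K'),\qquad K=Q+H,\qquad K'=\begin{pmatrix}Q-H&-C\\ C^T&0\end{pmatrix},
$$
so that $DP=\mathrm dP-KP+PK'$. For $r=\Sigma\rho$ and $\gamma=\Sigma/(w-\xi)$, the system (5) takes the Breitenlohner–Maison form [15]:
$$
D_\xi\binom r\chi=-\gamma\,\mathbb P_\xi\binom r\chi,\qquad D_\eta\binom r\chi=-\gamma^{-1}\mathbb P_\eta\binom r\chi,\qquad \mathbb P=\begin{pmatrix}0&P\\P^T&0\end{pmatrix}. \tag{6}
$$
Its compatibility conditions are
$$
D_\eta P_\xi=D_\xi P_\eta=\frac{P_\xi-P_\eta}{4\alpha},\qquad [D_\xi,D_\eta]=-[\mathbb P_\xi,\mathbb P_\eta]. \tag{7}
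$$

## The space of normalized global solutions

Fix $\xi_o>\eta_o$ and open intervals $J_\pm$ with $\xi_o\in J_+\subset(\eta_o,\infty)$ and $\eta_o\in J_-\subset(-\infty,\xi_o)$. We consider all smooth solutions on
$$
\mathcal D=\{(\xi,\eta)\in J_+\times J_-:\ \xi>\eta\}.
$$
This domain reaches $\alpha=0$ along $J_+\cap J_-$. The index $o$ marks values at $(\xi_o,\eta_o)$. There we use the gauge freedom to set $\mathbf\Psi=\mathbf I$, $\mathsf e=I$ and all potentials to zero.

Let $L_+$ be the segment from $\xi_o$ to $\xi$, and $L_-$ the segment from $\eta_o$ to $\eta$. Then $\mathbf\Psi$ is holomorphic off these cuts and equals $\mathbf I$ at $w=\infty$. We also use
$$
\lambda_+=\sqrt{\frac{w-\xi}{w-\xi_o}},\qquad \lambda_-=\sqrt{\frac{w-\eta}{w-\eta_o}},\qquad \lambda_\pm(\infty)=1,\qquad \Sigma=\lambda_+\lambda_-\Sigma_o .
$$
Two facts will be used repeatedly.

* For every point of $\mathcal D$ the cuts are separated by a gap inside $(\eta_o,\xi_o)$. By (4), $\mathbf W_o(w)$ is positive definite on $(\eta_o,\xi_o)$.
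* The integrals $\int|\gamma|\,\mathrm d\xi$ and $\int|\gamma|^{-1}\mathrm d\eta$ are bounded uniformly in $w$. So at each point of $\mathcal D$ the normalized fundamental matrix of (6) and its inverse are bounded in $w$.

## Monodromy data

Introduce the polynomial matrix
$$
\mathbf M(w)=-\Sigma_o^2\,\mathbf W_o^{-1}=\begin{pmatrix}I_d&-(w-\beta_o)I_d&0\\-(w-\beta_o)I_d&\alpha_o^2I_d&0\\0&0&-\Sigma_o^2I_n\end{pmatrix}.
$$
Monodromy data are two smooth curves of real $d$-planes, the row spaces of $d\times N$ matrices $\mathbf k_\pm(w)$, $w\in J_\pm$. We call them *admissible* if
$$
\mathbf k_\pm\mathbf M\,\mathbf k_\pm^T>0\quad\text{on }J_\pm . \tag{8}
$$
For $\eta_o<w<\xi_o$, the range that governs the approach to $\alpha=0$, this holds automatically.

We choose representatives with $\mathbf k\mathbf M\mathbf k^T=I$ and put $\mathbf l=\mathbf M\mathbf k^T$ and $\mathbf T=\mathbf I-2\,\mathbf l\mathbf k$. (Our $\mathbf l$ differs in sign from that of [1].) Then
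$$
\mathbf k\mathbf l=I,\qquad \mathbf W_o\mathbf l=-\Sigma_o^2\mathbf k^T,\qquad \mathbf T^2=\mathbf I,\qquad \mathbf T^T\mathbf W_o\mathbf T=\mathbf W_o. \tag{9}
$$

**(I)** *The relation*
$$
\mathbf\Psi(w-i0)=\mathbf\Psi(w+i0)\,\mathbf T_\pm(w),\qquad w\in L_\pm, \tag{10}
$$
*defines a bijection between normalized smooth solutions on $\mathcal D$ and admissible data. For all admissible data, the integral equation (13) below is uniquely solvable at every point of $\mathcal D$ and gives the inverse map.*

The proof occupies this section and the next two.

*The direct problem.* On $\eta=\eta_o$ let $\mathbf Z=\operatorname{diag}(\lambda_+I_d,I)\mathbf E\mathbf\Psi$, with block rows $Z_1,Z_2$. For $w\in J_+$ use $t=\lambda_+$ as the variable, so that $\xi=w-t^2(w-\xi_o)$. Then (5) gives
$$
D_tZ_1=2P_\xi Z_2,\qquad D_tZ_2=2\Sigma_o^2P_\xi^TZ_1,\qquad \mathbf Z|_{t=1}=\mathbf E_o(w).
$$
The coefficients are smooth in $(t,w)\in[0,1]\times J_+$, so $\mathbf Z_+(w)=\mathbf Z|_{t=0}$ is smooth and invertible. The system conserves $-\Sigma_o^2Z_1^TZ_1+Z_2^TZ_2$, whence $\mathbf Z_+\mathbf M\mathbf Z_+^T=\operatorname{diag}(I_d,-\Sigma_o^2I)$.

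Define $\mathbf k_+$ as the first $d$ rows of $\mathbf Z_+$. Then $\mathbf k_+\mathbf M\mathbf k_+^T=I$, and $\mathbf T_+=\mathbf Z_+^{-1}\Theta\mathbf Z_+$ with $\Theta=\operatorname{diag}(-I_d,I_{d+n})$.

In the variable $\xi$, the off-diagonal coefficients of this system contain the integrable factor $\lambda_+^{-1}$. So $\mathbf Z$ has continuous limits at $w\pm i0$, and both equal $\mathbf Z_+$ at $\xi=w$. Beyond that point $\lambda_+$ has opposite signs on the two sides, and the two propagators are conjugate by $\Theta$. This gives (10) for $\eta=\eta_o$. Propagation in $\eta$ multiplies $\mathbf\Psi$ on the left by a matrix holomorphic near $L_+$, so (10) persists. The construction of $\mathbf k_-$ is symmetric.

*Uniqueness.* If two solutions have the same data, $\mathbf\Psi_1\mathbf\Psi_2^{-1}$ has no jumps. By the boundedness noted above it is $O(|\Sigma|^{-1})$ near the ends of the cuts, so these singularities are removable. It therefore equals $\mathbf I$, and $\mathbf W_1=\mathbf W_2$.

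## Global solution of the linear singular integral equations

Parametrize the cuts by $\zeta_+(s)=\xi_o+sh_+$ and $\zeta_-(s)=\eta_o+sh_-$, where $h_+=\xi-\xi_o$, $h_-=\eta-\eta_o$ and $0\le s\le1$. Put $\omega(s)=\sqrt{(1-s)/s}$. Then
$$
\frac{h_\pm}\pi\int_0^1\frac{\omega(s)\,\mathrm ds}{\zeta_\pm(s)-w}=\lambda_\pm-1. \tag{11}
$$
Following [1], we seek $\mathbf\Psi^{-1}$ in the form
$$
\mathbf F(w)=\mathbf I+\sum_{a=\pm}\frac{h_a}\pi\int_0^1\frac{\omega(s)\,\mathbf l_a(\zeta_a(s))\,\varphi_a(s)}{\zeta_a(s)-w}\,\mathrm ds, \tag{12}
$$
with Hölder continuous $d\times N$ matrices $\varphi_\pm$. Alekseev's equation is
$$
-\sum_{a'=\pm}\frac{h_{a'}}\pi\,\mathrm{p.v.}\!\int_0^1\omega(s)\,\frac{\mathbf k_a(\zeta_a(t))\,\mathbf l_{a'}(\zeta_{a'}(s))}{\zeta_{a'}(s)-\zeta_a(t)}\,\varphi_{a'}(s)\,\mathrm ds=\mathbf k_a(\zeta_a(t)). \tag{13}
$$
The factor $h_a$ cancels in the term $a'=a$, so (13) makes sense also for $h_a=0$. The jump of $\mathbf F$ lies in the image of $\mathbf l$, and (13) says that $\mathbf k$ annihilates the mean of the two boundary values. Thus (13) gives $\mathbf F(w-i0)=\mathbf T\,\mathbf F(w+i0)$.

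*Reduction to a Fredholm equation.* Since $\mathbf k\mathbf l=I$ and the cuts are disjoint, the operator in (13) is $\mathcal S$ plus an integral operator with weight $\omega$ and a kernel smooth in $(s,t,\xi,\eta)$. Here $\mathcal S$ and its classical inverse [16] are
$$
\mathcal S\varphi(t)=-\frac1\pi\,\mathrm{p.v.}\!\int_0^1\frac{\omega(s)\varphi(s)}{s-t}\,\mathrm ds,\qquad
\mathcal S^{-1}g(t)=g(t)+\frac1\pi\int_0^1\frac{g(s)-g(t)}{\omega(s)(s-t)}\,\mathrm ds .
$$
The operator $\mathcal S^{-1}$ preserves smoothness. Applying it turns (13) into a Fredholm equation of the second kind on $C[0,1]$, all of whose solutions are smooth. If its kernel is trivial, the unique solution is real and smooth in $(s,\xi,\eta)$.

*The ends of the cuts.* Let $h_+\neq0$. Subtract from the density $\mathbf l_+\varphi_+$ the cubic polynomial which matches it to first order at $s=0,1$. By (11), the polynomial contributes $\lambda_+$ times itself plus a polynomial. The remainder times $\omega$, extended by zero, is of class $C^{1,1/2}$, so its Cauchy integral has a bounded derivative.

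Since $\mathbf W_o\mathbf l_+=0$ at $\xi_o$, near the fixed end we obtain
$$
\mathbf F,\ \mathbf F_\xi,\ \mathbf F_\eta=O(|w-\xi_o|^{-1/2}),\qquad \mathbf W_o\mathbf F=O(1). \tag{14}
$$
Near the moving end $w=\xi$,
$$
\mathbf F=\mathbf F_0+\lambda_+\mathbf F_1+O(\lambda_+^2),\qquad 2(w-\xi)\mathbf F_\xi=-\lambda_+\mathbf F_1+O(\lambda_+^2),\qquad \mathbf F_\eta=O(1). \tag{15}
$$
With $\Pi=\mathbf l_+(\xi)\mathbf k_+(\xi)$ we have $\Pi\mathbf F_1=\mathbf F_1$, and (13) gives $\Pi\mathbf F_0=0$. The analogous statements hold for $L_-$.

*Triviality of the kernel.* We use positivity, as is usual in vanishing lemmas for Riemann–Hilbert problems [17]. Take a real column solution of the homogeneous equation, and let $\mathbf x(w)$ be the corresponding sum of integrals in (12).

By (9), $\mathbf x^T\mathbf W_o\mathbf x$ has no jumps. Its singularities at the ends are removable by the estimates just given, and it is $O(1/w)$ at infinity. Hence it vanishes identically. In the gap $\mathbf x$ is real and $\mathbf W_o>0$, so $\mathbf x=0$ there, and then everywhere.

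The jump of $\mathbf x$ now gives $\varphi_a=0$ if $h_a\ne0$. If $h_a=0$, the equation for $\varphi_a$ reduces to $\mathcal S\varphi_a=0$. So (13) is uniquely solvable on all of $\mathcal D$.

## Calculation of the field components

It remains to verify (3). Let $h_\pm\ne0$; the resulting identities extend to $h_\pm=0$ by continuity. Write $\mathbf F=\mathbf I-\mathbf R/w+\dots$, where $\mathbf R$ is smooth on $\mathcal D$. By (9), (14) and (15), the matrix $\mathbf W=\mathbf F^T\mathbf W_o\mathbf F$ is entire. Therefore
$$
\mathbf W=\mathbf W_o-\mathbf\Omega\mathbf R-\mathbf R^T\mathbf\Omega ,
$$
which gives $\partial_w\mathbf W=\mathbf\Omega$ and $\mathbf W_{(3)(3)}=I_n$.

By (15), near $w=\xi$
$$
\mathbf F=(\mathbf I-\Pi+\lambda_+\Pi)\,(\mathbf F_*+O(\lambda_+)),\qquad \mathbf F_*=\mathbf F_0+\mathbf F_1 .
$$
The function $\det\mathbf F/(\lambda_+\lambda_-)^d$ has no jumps, and this formula bounds it at the moving ends. It is bounded at the fixed ends because its square is $\det\mathbf W/(-\Sigma^2)^d$. Hence it equals $1$. It follows that $\mathbf F_*$ is invertible, that $\mathbf\Psi=\mathbf F^{-1}$ exists off the cuts, and that $\det\mathbf W=(-\Sigma^2)^d$.

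The matrix $\mathbf\Psi_\xi\mathbf\Psi^{-1}=-\mathbf F^{-1}\mathbf F_\xi$ has no jumps and vanishes at infinity. At the fixed ends $\mathbf F^{-1}=\mathbf W^{-1}\mathbf F^T\mathbf W_o$ is bounded. So at $\xi_o$, $\eta_o$ and $\eta$ the matrix $\mathbf F^{-1}\mathbf F_\xi$ grows at most as an inverse square root, and it is regular there. At $w=\xi$, (15) gives
$$
-2(w-\xi)\mathbf F^{-1}\mathbf F_\xi\to\mathbf F_*^{-1}\Pi\mathbf F_*=:\mathbf U .
$$
Thus the first equation of (3) holds with a projector $\mathbf U=2\mathbf R_\xi$ of rank $d$. The second follows in the same way.

Finally, $\mathbf W$ is positive in the gap and non-degenerate on $(\eta,\xi)$. So $\mathbf W(\beta)>0$, and (4) gives a smooth solution with $\mathcal G>0$. By construction it satisfies (10) with the given $\mathbf T_\pm$. This proves (I).

## Kasner exponents for general monodromy data

Let $b\in J_+\cap J_-$. Since $\mathbf M(b)>0$, the singular values of
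$$
\Gamma(b)=\mathbf k_-(b)\,\mathbf M(b)\,\mathbf k_+^T(b)
$$
are the cosines of the principal angles between the planes $\mathbf k_\pm(b)$.

**(II)** *For every smooth solution, as $\alpha\to0$ and uniformly in the cone $|\beta-b|\le\alpha$, the quantities $\alpha H$, $\alpha C$ and $\alpha S_\beta$ tend to zero. The ordered eigenvalues of $\frac12\alpha\,\mathcal G^{-1}\mathcal G_\alpha$ tend to limits $p_1,\dots,p_d$, and, with multiplicities,*
$$
\{\cos^2\pi p_1,\dots,\cos^2\pi p_d\}=\operatorname{spec}\,\Gamma(b)\Gamma(b)^T. \tag{16}
$$
*If the planes $\mathbf k_+(b)$ and $\mathbf k_-(b)$ differ, then near the vertex of the cone $R_{MNPQ}R^{MNPQ}$ is bounded below by a positive multiple of $\alpha^{-2}$.*

*Decay of gradients.* This step adapts light-cone estimates known for $4D$ vacuum fields [9, 10, 18]. Put
$$
\tau=-\ln\alpha,\qquad y=(\beta-b)/\alpha\in[-1,1],\qquad X=2\alpha P_\xi,\qquad Y=-2\alpha P_\eta .
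$$
By (7),
$$
(D_\tau+(1+y)D_y)X=\tfrac12(Y-X),\qquad (D_\tau-(1-y)D_y)Y=\tfrac12(X-Y). \tag{17}
$$
Characteristics traced backwards in $\tau$ stay in $|y|\le1$. Let $A_0(\tau)$ be the maximum of $|X|$ and $|Y|$ over $y$. Integration along characteristics gives
$$
e^{\tau/2}A_0(\tau)\le e^{\tau_1/2}A_0(\tau_1)+\tfrac12\int_{\tau_1}^\tau e^{\tau'/2}A_0\,\mathrm d\tau' .
$$
By Gronwall's lemma, $A_0$ does not increase.

Apply $D_y$ to (17). The pair $D_yX$, $D_yY$ obeys the same system with extra terms $-D_yX$, $-D_yY$ on the right, and with curvature terms which are $O(|X-Y|)$ by (7). For the maximum $A_1$ of $|D_yX|$ and $|D_yY|$ the same argument gives
$$
A_1(\tau)\le e^{\tau_1-\tau}A_1(\tau_1)+\text{const}\int_{\tau_1}^\tau e^{\tau'-\tau}\max_y|X-Y|\,\mathrm d\tau'. \tag{18}
$$
In particular, $|X-Y|^2$ is uniformly Lipschitz in $(\tau,y)$.

With $\mu=\sqrt{(1-y)/(1+y)}$, equations (17) and an integration by parts give
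$$
\frac{\mathrm d}{\mathrm d\tau}\int_{-1}^1\big(\mu|X|^2+\mu^{-1}|Y|^2\big)\,\mathrm dy=-\int_{-1}^1\frac{|X-Y|^2}{\sqrt{1-y^2}}\,\mathrm dy .
$$
So $|X-Y|^2$ is integrable over the half-strip. Being Lipschitz, it tends to zero uniformly. By (18) and (17),
$$
X-Y,\quad D_yX,\quad D_yY,\quad D_\tau X,\quad D_\tau Y\ \longrightarrow\ 0\qquad\text{uniformly in }y. \tag{19}
$$

*A conserved holonomy.* Set $w=b$ in the rectangle $b<\xi\le\xi_o$, $\eta_o\le\eta<b$. Define
$$
\kappa=\sqrt{(\xi-b)(b-\eta)},\qquad \mathbf O=\operatorname{diag}(\kappa I_d,I)\,\mathbf E\mathbf\Psi,\qquad \widehat P=\begin{pmatrix}0&P\\-P^T&0\end{pmatrix}.
$$
Since $\mu^2=(b-\eta)/(\xi-b)$, equations (4) and (5) give
$$
\mathbf O^T\mathbf O=\mathbf W_o(b),\qquad D_\xi\mathbf O=\mu\,\widehat P_\xi\mathbf O,\qquad D_\eta\mathbf O=-\mu^{-1}\widehat P_\eta\mathbf O .
$$
The singularities of $\mu^{\pm1}$ are integrable, so $\mathbf O$ extends continuously to the two sides of the cone, away from its vertex.

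On the side $\xi=b$ we have $D_\eta\mathbf O=0$. At $(b,\eta_o)$ the first $d$ rows of $\mathbf O$ are $\kappa_o\mathbf k_+(b)$, by the definition of $\mathbf k_+$. Along this side they are therefore $\kappa_og_+\mathbf k_+(b)$ with $g_+$ orthogonal. Likewise they are $\kappa_og_-\mathbf k_-(b)$ on the side $\eta=b$.

Let $\mathcal T$ be the propagator from $y=-1$ to $y=1$, at fixed $\alpha$, of
$$
D_y\mathbf O=\tfrac12\big(\mu\widehat X+\mu^{-1}\widehat Y\big)\mathbf O=\frac{\alpha(\widehat P_\alpha-y\widehat P_\beta)}{\sqrt{1-y^2}}\,\mathbf O . \tag{20}
$$
It is the orthogonal matrix $\mathbf O|_{y=1}\mathbf W_o^{-1}\mathbf O^T|_{y=-1}$. Its upper left $d\times d$ block is therefore $g_-\Gamma(b)g_+^T$, for every $\alpha$.

On the other hand, use a frame parallel along $y$. By (19), $X$ and $Y$ both equal $X_0+o(1)$, where $X_0=X|_{y=0}$. Since $\frac12\int(\mu+\mu^{-1})\,\mathrm dy=\pi$, we get $\mathcal T=\exp(\pi\widehat X_0)+o(1)$. The upper left block of this exponential is $\cos\big(\pi\sqrt{X_0X_0^T}\big)$.

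Let $\nu_j(\tau)$ be the ordered singular values of $X_0$. The numbers $\cos^2\pi\nu_j$ thus approach the spectrum of $\Gamma\Gamma^T$. Each $\nu_j$ is bounded and continuous, and its limit points lie in a discrete set. Hence it has a limit $\nu_j^\infty$.

*Decay of the gauge fields.* On $y=0$ write $\frac12(X+Y)=(s+h,c)$, where $s=\alpha S_\alpha$, $h=\alpha H_\alpha$ and $c=\alpha C_\alpha$. The trace of the first block of $D_\tau(X+Y)=o(1)$ gives
$$
\partial_\tau\operatorname{tr}s=2|h|^2+|c|^2+o(1). \tag{21}
$$
Along a sequence $\tau\to\infty$ on which $h,c\to0$, the function $\operatorname{tr}s$ can accumulate only in the finite set $\{\sum_j\pm\nu_j^\infty\}$. By (21), any level outside this set is eventually crossed only upwards. So the bounded function $\operatorname{tr}s$ converges.

The integral of $2|h|^2+|c|^2$ over $[\tau,\tau+1]$ then tends to zero. This function is Lipschitz, so $h,c\to0$. The eigenvalues of $s$, which are those of $\frac12\alpha\,\mathcal G^{-1}\mathcal G_\alpha$, can now accumulate only at $\pm\nu_j^\infty$. Hence they converge, and (16) follows.

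Let $\nabla$ be the connection defined by $Q$ alone. We have $\alpha P_\beta=\frac12(X-Y)\to0$, so (19) gives $\nabla_yX,\nabla_yY\to0$. All the limits are therefore uniform in $y$. Since $\alpha H,\alpha C\to0$, also $\nabla_\tau X,\nabla_\tau Y\to0$.

*The curvature.* We have $\alpha\Phi_\alpha\to p_\Phi=(\sum p_j-1)/d$. The Einstein-frame exponents $q_j=p_j-p_\Phi$ satisfy $\sum_{j=1}^dq_j=1$. By (2), $\alpha\partial_\beta\ln f\to0$ and
$$
\alpha\partial_\alpha\ln f\to2q_0:=\sum_{j=1}^dq_j^2+d\,p_\Phi^2-1 .
$$
The orthonormal components of $\alpha^2fR_{MNPQ}$ are universal polynomials in $\alpha(S-I\,\mathrm d\Phi)$, $\alpha\,\mathrm d\ln f$ and their first derivatives $\alpha\nabla$. These derivatives tend to zero, because by (2) both quantities are polynomials in $X$ and $Y$. The limit is thus the same as for the metric $\alpha^{2q_0}(-\mathrm d\alpha^2+\mathrm d\beta^2)+\sum\alpha^{2q_j}\mathrm dx_j^2$:
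$$
(\alpha^2f)^2R_{MNPQ}R^{MNPQ}\to4\sum_{i=0}^dq_i^2(q_i-q_0-1)^2+4\sum_{0\le i<j\le d}q_i^2q_j^2 .
$$
If this limit is zero, one $q_j$ with $j\ge1$ equals $1$ and all the others, including $q_0$, vanish. Then $p_\Phi=0$, all $p_j$ are integers, and by (16) the two planes coincide. Otherwise the limit is positive. In that case the bound $\alpha f\le\alpha_of_o$, which follows from (2), completes the proof of (II).

## Strong cosmic censorship

Consider smooth Cauchy data on a slice $\alpha=\alpha_1$ with topology $T^{D-1}$. The metric and the field strengths are periodic in $\beta$; the potentials need not be. Equations (2) determine $f$ up to a constant factor, and they give $\partial_\beta\ln(fe^{2\Phi})=2\alpha\operatorname{tr}(P_\alpha P_\beta^T)$. So the only constraint is
$$
\oint\operatorname{tr}(P_\alpha P_\beta^T)\,\mathrm d\beta=0. \tag{22}
$$
Three further theories are contained in (1). Each has a constant dilaton, that is, $\operatorname{tr}S=\mathrm d\ln\alpha$.

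* Vacuum gravity has $H=C=0$.
* $5D$ minimal supergravity has $d=3$, $n=1$ and $H_{ij}=\frac12\epsilon_{ijk}{*C_k}$. This is the frame form of the constraints given in [1].
* $4D$ Einstein–Maxwell theory has $d=n=2$ and $H=0$, with $F^{(2)}$ the Hodge dual of $F^{(1)}$. The sources $\sum F_{MN}F^{MN}$ and $\sum F\wedge F$ of the dilaton and the three-form then vanish.

The Gronwall estimate for $A_0$, applied on whole slices, bounds $P$ on every compact interval of $\alpha$. So, as in [18], the solution of the semilinear system (1) exists for $0<\alpha<\infty$.

**(III)** *In heterotic string gravity and in each of these three theories there is a $C^\infty$-open and dense set of such data with the following properties. The Kretschmann scalar diverges along every causal curve approaching $\alpha=0$, and the space-time has no proper $C^2$ extension.*

For each $b$, solve (20) on the segment $|\beta-b|\le\alpha_1$ of the initial slice, lifted to the universal cover. Let $\Delta(b)$ be the upper right block of $\mathcal T$. Normalize the solution at a point whose rectangle contains this segment. Since $\mathcal T$ is orthogonal, the planes $\mathbf k_\pm(b)$ coincide exactly when $\Delta(b)=0$.

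We take the set of data with $\Delta(b)\ne0$ for all $b$. It is open, because $b$ ranges over a circle.

*Density.* Let $\Delta(b)=0$, so that $\mathcal T=\operatorname{diag}(\mathcal T_1,\mathcal T_2)$. Perturb only $S_\alpha$, by $\delta S_\alpha=u(\beta)\,a$ with $a$ constant, symmetric and traceless. This preserves the conditions which define each theory, and it leaves $D_y$ unchanged.

Let $u\ge0$ be a periodic bump supported just to the left of $b+\alpha_1$, with $\alpha_1\int u\,(1-y^2)^{-1/2}\mathrm dy=1$ over this bump. As the support shrinks to the endpoint, $\oint u\,\mathrm d\beta\to0$. The other periodic copies of the bump in the segment stay away from its ends and contribute $o(1)$. Variation of constants in (20) then gives
$$
\delta\Delta(b)\to(a,0)\,\mathcal T_2 .
$$
The violation of (22) is also $o(1)$. We remove it exactly by subtracting from $\delta S_\alpha$ an $o(1)$ multiple of the traceless part of $S_\beta$. If that part vanishes identically, there is no violation.

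Since $d\ge2$, there are two independent matrices $a$. We thus have two allowed perturbations with linearly independent $\delta\Delta(b)$.

By compactness of the zero set of $\Delta$, finitely many such perturbations, with coefficients $\varepsilon\in\mathbb R^k$, make $\partial_\varepsilon\Delta$ of rank at least two at every zero of $\Delta(b,\varepsilon)$ with small $\varepsilon$. All these data satisfy (22), which is linear in $S_\alpha$. The zero set lies locally in submanifolds of dimension $k-1$, so its projection to $\mathbb R^k$ has measure zero. Hence there are arbitrarily small $\varepsilon$ for which $\Delta$ has no zeros.

*Inextendibility.* On a causal curve $|\mathrm d\beta|\le|\mathrm d\alpha|$. If $\alpha\to0$, the curve therefore lies in one cone $|\beta-b|\le\alpha$, and (II) applies.

In a proper $C^2$ extension, some timelike geodesic leaves the space-time in finite proper time with bounded curvature [11]. It cannot have $\alpha\to0$, so it has $\alpha\to\infty$. This is excluded by the argument of Dafermos and Rendall [19]. The Killing vectors are Jacobi fields along the geodesic and remain bounded, whereas their Gram determinant is proportional to $\alpha^2$. This proves (III).

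## 5D minimal supergravity

Put $m=(w-\beta+\Sigma)/\alpha$, with $\Sigma\sim w$ at infinity, so that $m^{-1}=(w-\beta-\Sigma)/\alpha$. Split $\chi=(\sigma,z)\in\mathbb C^d\oplus\mathbb C^n$ and let $\theta_\pm=\sigma\pm r$. Regarding these coordinates as linear forms, define
$$
\varpi=\sum_jr_j\wedge\sigma_j,\qquad \Lambda_\pm=\theta_{\pm1}\wedge\dots\wedge\theta_{\pm d},\qquad \Lambda=\tfrac12\big(m^{-1}\Lambda_+-m\Lambda_-\big).
$$
For $d=3$, $n=1$ put $\phi=\Lambda+z\wedge\varpi$. In terms of $\psi$, each of $\varpi$, $\Lambda$ and $\phi$ is $\Sigma$ times a polynomial in $w$, because $\Sigma\to-\Sigma$ interchanges $\theta_\pm$ and inverts $m$.

**(IVa)** *A solution with $d=3$, $n=1$ belongs to minimal supergravity if and only if $\phi_o/\Sigma_o$ vanishes on $\ker\mathbf k_\pm(w)$ for all $w\in J_\pm$. In the affine coordinates $\mathbf k\sim(I,\mathbf u,\mathbf v)$ of [1], this means that each of the pairs $(\mathbf u_\pm,\mathbf v_\pm)$ obeys*
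$$
\begin{gathered}
\operatorname{tr}\operatorname{adj}\mathbf u-2(w-\beta_o)\det\mathbf u=\alpha_o^{-2},\\
\epsilon_{ijk}u_{jk}+\alpha_o\big[\big(I\operatorname{tr}\mathbf u-\mathbf u-2(w-\beta_o)\operatorname{adj}\mathbf u\big)\mathbf v\big]_i=0 .
\end{gathered}\tag{23}
$$
Here $\operatorname{adj}$ is the adjugate. To obtain (23), substitute $\theta_\pm=\psi_2+\alpha_om_o^{\pm1}\psi_1$, $z=\psi_3$ and $\psi_1=-\mathbf u\psi_2-\mathbf v\psi_3$ in $\phi_o$. The four equations leave eight functions on each cut, the dimension of the known coset $G_{2(2)}/SO(4)$ of this theory [20].

*A parallel three-form.* Let a prime denote $\partial_\xi$ (with $\varepsilon=1$) or $\partial_\eta$ (with $\varepsilon=-1$), and put $g=\gamma^\varepsilon$. Then $g+1=\varepsilon m(g-1)$ and $m'=-gm(\ln\alpha)'$. The system (6) reads
$$
\begin{gathered}
\theta_\pm'=(Q\mp gS)\theta_\pm-(1\pm g)(H\theta_\mp+Cz),\\
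z'=\tfrac12C^T\big((1-g)\theta_++(1+g)\theta_-\big).
\end{gathered}\tag{24}
$$
Write $H_{ij}=\frac12\epsilon_{ijk}\mathsf h_k$ and $\delta=C-\varepsilon\mathsf h$. Differentiating $\phi$ along (24) gives
$$
\begin{aligned}
\phi'={}&-\tfrac g2\big(\operatorname{tr}S-(\ln\alpha)'\big)\big(m^{-1}\Lambda_++m\Lambda_-\big)\\
&+\sum_\pm\frac{1\mp g}2\Big(\varpi\wedge\delta_i\theta_{\pm i}\pm\frac\varepsilon2\,\epsilon_{ijk}\delta_i\,z\wedge\theta_{\pm j}\wedge\theta_{\pm k}\Big).
\end{aligned}
$$
So $\phi$ is parallel exactly when the supergravity constraints hold.

*Necessity.* If $\phi$ is parallel, then $\lambda_+\lambda_-\,\mathbf\Psi^*(\phi/\Sigma)=\phi_o/\Sigma_o$. Comparing the two sides of a cut gives $\mathbf T^*\phi_o=-\phi_o$. Since $\mathbf T$ is the identity on $\ker\mathbf k$, the form vanishes there.

*Sufficiency.* The system (6) preserves the bilinear form $\langle\cdot,\cdot\rangle$ with square $\theta_+\cdot\theta_-+z^2$. For $|m|=1$, imaginary $r$ and real $\sigma,z$, the form $\phi/i$ is the standard $G_2$ form [21]. By analytic continuation, the product defined by $\langle x\times y,\cdot\rangle=\phi(x,y,\cdot)$ therefore satisfies
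$$
\langle x\times y,x\times y\rangle=\langle x,y\rangle^2-\langle x,x\rangle\langle y,y\rangle. \tag{25}
$$

Suppose that $\phi_o$ vanishes on $\mathcal N=\ker\mathbf k(w)$, where $\Sigma_o\neq0$. By (9), $\mathcal N$ is non-degenerate and $\mathcal N^\perp$ is the image of $\mathbf l$. For non-null $x\in\mathcal N$, the map $y\mapsto x\times y$ is a similarity of $x^\perp$. It sends $\mathcal N\cap x^\perp$ onto $\mathcal N^\perp$, and so it sends $\mathcal N^\perp$ into $\mathcal N$. Thus $\phi_o(\mathcal N,\mathcal N^\perp,\mathcal N^\perp)=0$, and $\mathbf T^*\phi_o=-\phi_o$.

Let $\tilde\phi$ be the parallel form with initial value $\phi_o$. In terms of $\psi$, the form $\tilde\phi/\Sigma$ now has no jumps. In the variables $(r,\sigma,z)$, the part of $\tilde\phi$ odd in $r$ is then single-valued, and the even part is $\Sigma$ times a single-valued form.

The fundamental matrix of (6) and its inverse are bounded, so $\tilde\phi=O(1+|w|)$. The two single-valued forms are therefore polynomials in $w$, of degrees at most $1$ and $0$. At $w=\infty$ we have $g=1$, and $\theta_-$ decouples in (24). The leading term is thus a multiple of $\Lambda_-$, and
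$$
\tilde\phi=a\Lambda+\phi_0,
$$
with $a$ and $\phi_0$ independent of $w$.

The form $\tilde\phi$ satisfies (25) for all $m$. For $\nu\in\mathbb C^3$ let $\iota_\nu$ denote contraction with $\nu\cdot\partial/\partial\theta_-$. The coefficient of $m^{-1}$ in (25) says that $\iota_\nu\phi_0(x,y)=0$ whenever $\nu$ is the ordinary vector product of $\theta_+(x)$ and $\theta_+(y)$. So $\iota_\nu\phi_0$ vanishes on the hyperplane $\nu\cdot\theta_+=0$, and it is divisible by $\nu\cdot\theta_+$.

It follows that $\iota_{\nu'}\iota_\nu\phi_0$ is a multiple of both $\nu\cdot\theta_+$ and $\nu'\cdot\theta_+$, and hence vanishes. Thus $\phi_0$ is at most linear in $\theta_-$. The coefficient of $m$ gives the same for $\theta_+$. So $\phi_0=z\wedge A_{ij}\theta_{+i}\wedge\theta_{-j}$, and divisibility makes every $\nu$ an eigenvector of $A$. Hence $\phi_0=a_1z\wedge\varpi$.

Now (25) with $x=\partial_z$ gives $a_1^2=1$, and with $x=\partial_{\sigma_1}$, $y=\partial_{\sigma_2}$ it gives $a^2=1$. By continuity from the point of normalization, $a=a_1=1$. Thus $\phi=\tilde\phi$ is parallel, which proves (IVa).

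## Vacuum gravity in D dimensions

**(IVb)** *A solution with $n=0$ is a vacuum solution if and only if $\varpi_o/\Sigma_o$ and $\Lambda_o/\Sigma_o$ vanish on $\ker\mathbf k_\pm(w)$. In affine coordinates this means*
$$
\mathbf u_\pm=\mathbf u_\pm^T,\qquad \det(I-\alpha_om_o\mathbf u_\pm)=m_o^2\det(I-\alpha_om_o^{-1}\mathbf u_\pm).
$$

By (24), $\varpi$ is parallel exactly when $H=0$. In that case $\Lambda$ is parallel exactly when $\operatorname{tr}S=\mathrm d\ln\alpha$. Necessity follows as before.

Conversely, if $\varpi_o$ vanishes on $\mathcal N$, the map $\theta_\pm\mapsto\pm\theta_\pm$ interchanges $\mathcal N$ and $\mathcal N^\perp$. So it anticommutes with $\mathbf T$, and $\mathbf T^*\varpi_o=-\varpi_o$. The parallel transport $\tilde\varpi$ is bounded in $w$, so it equals $A_{ij}\,r_i\wedge\sigma_j$ with $A$ independent of $w$. At $w=\infty$ the transport preserves the subspace $\theta_-=0$, on which $\varpi(x,\cdot)=\langle x,\cdot\rangle$. This forces $A=I$, and hence $H=0$.

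Next, $\mathbf T^*$ interchanges the lines spanned by $\Lambda_+$ and $\Lambda_-$. Neither form vanishes on $\mathcal N$, because $\mathcal N\cap\mathcal N^\perp=0$. So $\Lambda_o|_{\mathcal N}=0$ gives $\mathbf T^*\Lambda_o=-\Lambda_o$.

By (24), the transport of $\Lambda_o$ is $\frac12(c_+\Lambda_+-c_-\Lambda_-)$ with $c_+c_-=1$. The polynomial argument above gives $c_\pm=am^{\mp1}+a_\pm$, with $a$ and $a_\pm$ independent of $w$. Hence $a_\pm=0$ and $a=1$, so $\Lambda$ is parallel.

## Solutions and their monodromy data

In affine coordinates, (16) says that the numbers $\cos^2\pi p_j(b)$ are the eigenvalues of $\Gamma_{++}^{-1}\Gamma_{+-}\Gamma_{--}^{-1}\Gamma_{-+}$, where
$$
\Gamma_{aa'}=I-(b-\beta_o)(\mathbf u_a+\mathbf u_{a'}^T)+\alpha_o^2\,\mathbf u_a\mathbf u_{a'}^T+(\xi_o-b)(b-\eta_o)\,\mathbf v_a\mathbf v_{a'}^T
$$
and the data are evaluated at $w=b$. No integral equation has to be solved to find these numbers.

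As a check, take $\mathcal G=\operatorname{diag}\big((\alpha/\alpha_o)^{2p_j}\big)$ with $\mathcal B=\mathcal A=0$. For each exponent $p$, (24) gives $\theta_\pm\propto m^{\pm p}$. Put $w=\beta_o+\alpha_o\cos\vartheta_+$ and $\vartheta_-=\pi-\vartheta_+$. The corresponding entries of the data are
$$
\mathbf k_\pm=\frac1{\sin\vartheta_\pm}\Big(\sin(1-p)\vartheta_\pm,\ \ \mp\alpha_o^{-1}\sin p\vartheta_\pm\Big),\qquad \mathbf k_-\mathbf M\mathbf k_+^T=\cos\pi p,
$$
in agreement with (16). The example shows that the angles alone cannot fix the signs and integer parts of the $p_j$. It also shows that matching is necessary but not sufficient for bounded curvature: the vacuum Kasner solution with $(p_1,p_2)=(2,-1)$ has matched data and is singular.

For $4D$ vacuum fields $p_{1,2}=(1\pm v)/2$, where $v$ is the asymptotic velocity of [10]. Formula (16) then shows that $\cos\pi v(b)$ is smooth for every smooth solution. This holds even at spikes [22], where $v$ itself is discontinuous.

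## Concluding remarks

For spacelike isometries, the monodromy data are global coordinates on the space of smooth solutions, and their relative position at $w=b$ controls the singularity at $\beta=b$. Censorship follows because the coincidence of the two planes has codimension at least two, while $b$ is a single parameter.

Stationary fields are not covered, since the positivity of $\mathbf W_o$ between the cuts is lost there. We have also not treated derivatives which are unbounded at the wavefronts, or determined the signs and integer parts of the exponents from the full curves $\mathbf k_\pm$.
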